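\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{propo}[lemm]{Proposition}
\newtheorem{assump}[lemm]{Assumption}
\newtheorem{rema}[lemm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}

\begin{document}

\title[Chaotic scattering of two solitary waves for NLS]{Chaotic scattering of two nearly equal solitary waves for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that slow collisions of two nearly equal solitary waves of the nonlinear Schr\"odinger equation are chaotic, as Zhu and Yang predicted from numerical simulations. The result holds in dimension $d\le3$ for the powers $1+\frac4{d+1}<p<1+\frac4d$ outside a discrete set. For every $n$, there are intervals of incoming phases for which the waves bounce $n$ times, with prescribed numbers of turns of their relative phase, and then separate. These intervals accumulate on a Cantor set, near which the ratio of the outgoing speed to the incoming speed is unbounded. The solutions are described from $t=-\infty$ until the distance between the outgoing waves is a negative power of their speed.

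We adapt the method of Pilod and Valet for the Zakharov-Kuznetsov equation. The interaction is computed only along the directions of the symmetries, and the rest of it is absorbed by a modified energy. This leads to a Hamiltonian system with two degrees of freedom, for which we construct symbolic dynamics by a non-perturbative argument.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The nonlinear Schr\"odinger equation}

Consider the equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+f(u)=0,\qquad (t,x)\in\R\times\R^d,\quad d\in\{1,2,3\}.
\end{equation}
The main example is $f(u)=|u|^{p-1}u$ with $2<p<1+\frac4d$. More generally, let $f(u)=g(|u|^2)u$ with $g$ real. Viewing $f$ as a map of $\R^2$, we assume that
\begin{equation}\label{hyp:f}
f\in C^2,\qquad f'(0)=0,\qquad |f''(u)|\lesssim1+|u|^{p-2}
\end{equation}
for some $p\ge2$, with $p<5$ if $d=3$. We write $f=\nabla F$ with $F(0)=0$.

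The Cauchy problem is locally well-posed in $H^1$. A solution can be continued as long as its $H^1$ norm is bounded, and $H^2$ regularity persists \cite{Caz}. We work with \emph{axial} functions, that is, functions of $x_1$ and $|(x_2,\dots,x_d)|$. The flow preserves this class, and it is no restriction when $d=1$.

\subsection{Solitary waves}

We make the usual stability assumption.

\begin{assump}\label{hyp:Q}
There is a positive radial solution $Q\in H^1$ of $-\Delta Q+Q=f(Q)$. On real functions, $-\Delta+1-f'(Q)$ has exactly one negative eigenvalue, and its kernel is spanned by the $\partial_jQ$. Thus $Q=Q_1$ lies on a $C^2$ branch of radial solutions of $-\Delta Q_\omega+\omega Q_\omega=f(Q_\omega)$. The mass $M(\omega)=\int Q_\omega^2$ satisfies $M'(1)>0$.
\end{assump}

For $\sigma=(y,\beta,\gamma,\omega)\in\R^4$ with $\omega$ close to $1$, set
\[
R_\sigma(x)=e^{i\gamma+i\beta(x_1-y)}Q_\omega(x-ye_1).
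\]
This is a solution of \eqref{NLS} when $\beta,\omega$ are constant, $\dot y=2\beta$ and $\dot\gamma=\omega+\beta^2$. We recall some classical facts, for which we refer to \cite{GNN,Wei,Caz}.

\begin{propo}\label{propo:Q}
Under Assumption \ref{hyp:Q}, the following holds.
\begin{itemize}
\item[(i)] $r^{\frac{d-1}2}e^rQ(r)$ has a positive limit as $r\to\infty$, and $c_Q=\int f(Q)e^{-x_1}dx>0$.
\item[(ii)] For $\omega$ close to $1$ and $|\beta|\le1$, the function $R_\sigma$ and its derivatives of order at most two in $(x,\sigma)$ are $O(e^{-0.99|x-ye_1|})$.
\item[(iii)] If $\eps\in H^1$ is axial and orthogonal to $Q$, $x_1Q$ and $i\partial_\omega Q_\omega|_{\omega=1}$ for the real scalar product of $L^2$, then $\langle(-\Delta+1-f'(Q))\eps,\eps\rangle\gtrsim\|\eps\|_{H^1}^2$.
\end{itemize}
\end{propo}

Slow collisions will depend on the nonlinearity only through the number
\[
\mu=\frac{M(1)}{2M'(1)}.
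\]
Assumption \ref{hyp:Q} holds for the powers $2<p<1+\frac4d$ \cite{Kwo,Wei}, and then $\mu=\frac{p-1}{4-d(p-1)}$. It also holds for $d=1$ and $f(u)=|u|^2u+\kappa|u|^4u$ with $\kappa>0$. In that case $\mu=(r+r^{-1})\arctan r>1$, where $r^2=\frac{16}3\kappa$.

\subsection{Multi-bounce collisions}

Simulations of non-integrable equations show that two solitary waves may meet, move apart, and return several times before they escape. Campbell, Schonfeld and Wingate \cite{CSW} found such \emph{resonance windows} for the $\phi^4$ model, and their fractal arrangement was observed in \cite{AOM}. Goodman and Haberman \cite{GH} explained this pattern in finite-dimensional models. In these collisions the waves overlap, and the models are not derived with an error estimate.

Zhu and Yang \cite{ZY} discovered a similar pattern for \eqref{NLS} in dimension one, in a regime where the waves interact only through their tails. Extending the formal computation of Karpman and Solov'ev \cite{KS} for the cubic equation, they obtained the system
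\begin{equation}\label{ODE}
Z''=-e^{-Z}\cos\theta,\qquad \theta''=\mu e^{-Z}\sin\theta
\end{equation}
for the rescaled distance $Z$ and the relative phase $\theta$. For $\mu>1$, their simulations of \eqref{NLS} and \eqref{ODE} show a fractal dependence of the outgoing speed on the initial phase. Zhu, Haberman and Yang \cite{ZHY} then derived a separatrix map by formal asymptotics for $\mu$ close to $1$.

Rigorous results on collisions describe much simpler motions. Martel and Merle \cite{MM11} described the collision of two nearly equal waves for the quartic Korteweg-de Vries equation. Pilod and Valet \cite{PV} did so for the Zakharov-Kuznetsov equation, whose waves are not explicit. In both cases the distance follows a system with one degree of freedom and there is a single bounce.

For Schr\"odinger equations, fast collisions were studied in \cite{AFS}, and the collision of a large wave with a small one in \cite{Per}. Holmer and Lin \cite{HL} justified the reduced dynamics for the one-dimensional cubic equation with equal or opposite phases. Nguyen \cite{Ng} constructed two waves at logarithmic distance. Moutinho \cite{Mou} proved that slow odd collisions in dimension one are almost elastic. In these works on slow waves, a symmetry freezes the relative phase. For the Hartree equation, Wu \cite{Wu} recently studied two waves near elliptic orbits over finite times.

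To our knowledge, neither multi-bounce windows nor their fractal accumulation had been proved for \eqref{NLS}, and we know of no proof for \eqref{ODE} either.

\subsection{Statement of the results}

Let $\delta>0$ be small and define $z_\delta\sim2|\ln\delta|$ by
\begin{equation}\label{def:zdelta}
8c_QQ(z_\delta)=M(1)\delta^2.
\end{equation}
Given $V>0$ and $\Omega,\vartheta\in\R$, define $\sigma_1^0(t)$ (upper signs) and $\sigma_2^0(t)$ (lower signs) by
\[
y^0=\pm\tfrac12(z_\delta-V\delta t),\quad \beta^0=\mp\tfrac14V\delta,\quad \omega^0=1\pm\tfrac12\Omega\delta,\quad \gamma^0=\big(\omega^0+(\beta^0)^2\big)t\pm\tfrac12\vartheta .
\]
These two waves approach each other at relative speed $V\delta$, and their frequencies differ by $\Omega\delta$. An \emph{incoming solution with phase $\vartheta$} is an axial $H^1$ solution of \eqref{NLS} such that, for every $N$,
\begin{equation}\label{incoming}
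\|u(t)-R_{\sigma_1^0(t)}-R_{\sigma_2^0(t)}\|_{H^1}=O(|t|^{-N})\qquad\text{as }t\to-\infty.
\end{equation}
For the nonlinearities listed above, Martel and Merle \cite{MM06} constructed such a solution, with exponential convergence. It is a limit of solutions equal to the sum of the two waves at times $t_n\to-\infty$, so it is axial. Our statements hold for every incoming solution.

We will decompose
\begin{equation}\label{decomp}
u=R_{\sigma_1(t)}+R_{\sigma_2(t)}+\eps,\qquad z=y_1-y_2,\qquad \varphi=\gamma_1-\gamma_2,
\end{equation}
with $C^1$ parameters $\sigma_j=(y_j,\beta_j,\gamma_j,\omega_j)$. An \emph{exchange} is a time at which $\omega_1=\omega_2$.

In Section \ref{sec:sep} we define a discrete set $\mathcal E\subset[3,\infty)$, and an integer $\nu=\nu(\mu)\ge1$ for each $\mu\in(1,\infty)\setminus\mathcal E$. We have $\nu=1$ for $1<\mu<3$. A \emph{word} is a finite sequence $w=(k_1,\dots,k_n)$ of integers $k_i\ge2$, with $n\ge0$.

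\begin{theo}[Chaotic scattering]\label{maintheo}
Let $\mu\in(1,\infty)\setminus\mathcal E$ and $0<\sqrt\mu\,V<\Omega$. For each word $w=(k_1,\dots,k_n)$, there are a nonempty open interval $J_w$ and a continuous unbounded function $V^+:J_w\to(0,\infty)$ with the following property.

For every compact set $J\subset J_w$, there are $\alpha,C,\delta_0>0$ such that, if $\delta<\delta_0$ and $\vartheta\in J$, any incoming solution with phase $\vartheta$ exists up to time $T_\delta=\delta^{-1-\alpha}$. It has the form \eqref{decomp} on $(-\infty,T_\delta]$, and:
\begin{itemize}
\item[(i)] \emph{Two separated waves.} $\|\eps(t)\|_{H^1}\le\delta^{9/8}$ and $z(t)\ge z_\delta-C$.
\item[(ii)] \emph{Prescribed itinerary.} There are exactly $(n+1)\nu$ exchanges $t_1<t_2<\cdots$, and
\[
(2l_j-1)\pi<|\varphi(t_{j+1})-\varphi(t_j)|<2l_j\pi,
\]
where $l_j=k_i$ if $j=i\nu$, and $l_j=1$ otherwise.
\item[(iii)] \emph{Bounces.} $z(t_j)\le z_\delta+C_0$, where $C_0$ depends only on $(\mu,V,\Omega)$. For every $L$ there is $k_L$, depending only on $(L,\mu,V,\Omega)$, such that $\max_{[t_j,t_{j+1}]}z\ge z_\delta+L$ if $l_j\ge k_L$.
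\item[(iv)] \emph{Separation.} As $\delta\to0$, uniformly on $J$,
\[
z(T_\delta)=(V^+(\vartheta)+o(1))\delta^{-\alpha},\qquad 2(\beta_1-\beta_2)(T_\delta)=(V^+(\vartheta)+o(1))\delta .
\]
\end{itemize}
Moreover, there is a Cantor set $\mathcal C\subset\R$ such that every neighbourhood of a point of $\mathcal C$ contains, for arbitrarily long words $w$, a subinterval of $J_w$ on which $V^+$ is unbounded.
\end{theo}

\begin{rema}
For pure powers, $\mu>1$ means $p>1+\frac4{d+1}$. The range $1<\mu<3$, which contains no exceptional value, is $3<p<4$ for $d=1$, $\frac73<p<\frac{19}7$ for $d=2$, and $2<p<\frac{11}5$ for $d=3$.

The condition $\mu>1$ is sharp for \eqref{ODE}: if $\mu\le1$, a solution with non-constant $\theta$ has at most one exchange (Lemma \ref{lemm:mono}). The first exceptional value is $\mu=3$. There $\zeta=Z+i\theta$ solves $\zeta''=-2e^{-\zeta}+e^{-\bar\zeta}$, which is a real form of the three-particle Toda lattice.
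\end{rema}

\begin{rema}
We do not describe $u$ after $T_\delta$. At that time the interaction is smaller than any power of $\delta$. However, the stability theorem of Martel, Merle and Tsai \cite{MMT} does not apply, in particular because the difference of the frequencies is much larger than the square of the relative speed.

Reversing time gives a statement for all future times. The solution $\bar u(T_\delta-t)$ starts as two distant approaching waves, follows the reversed itinerary, and converges to the sum of two receding waves as $t\to+\infty$.
\end{rema}

The link between \eqref{NLS} and \eqref{ODE} holds for every $\mu$. Let $(Z,\theta)$ be the solution of \eqref{ODE} such that
\begin{equation}\label{ODE:in}
(Z(s)+Vs,\ Z'(s),\ \theta(s)-\Omega s,\ \theta'(s))\to(0,-V,\vartheta,\Omega)\qquad\text{as }s\to-\infty.
\end{equation}
We call $\vartheta$ \emph{regular} if this solution is global and $Z'$ has a positive limit $V^+(\vartheta)$ at $+\infty$. For a decomposition \eqref{decomp}, define functions of $s=\delta t$ by
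\[
\tilde Z=z-z_\delta,\qquad\tilde\theta=\varphi,\qquad U=\frac{2(\beta_1-\beta_2)}\delta,\qquad W=\frac{\omega_1+\beta_1^2-\omega_2-\beta_2^2}\delta .
\]

\begin{theo}[Validity of the limiting system]\label{theo:limit}
Let $V>0$, $\Omega\in\R$, and let $J$ be a compact set of regular phases. There are $\alpha,C,\delta_0>0$ such that, for $\delta<\delta_0$ and $\vartheta\in J$, any incoming solution has the form \eqref{decomp} on $(-\infty,\delta^{-1-\alpha}]$, with
\[
\|\eps\|_{H^1}\le\delta^{9/8},\qquad z\ge z_\delta-C,\qquad|\omega_j-1|+|\beta_j|\le C\delta,\qquad|\dot\beta_j|\le C\delta^2 .
\]
Moreover, uniformly on $J$,
\begin{equation}\label{est:limit}
\sup_{s\le\delta^{-\alpha}}\Big(\frac{|\tilde Z-Z|+|\tilde\theta-\theta|}{1+s_+}+|U-Z'|+|W-\theta'|+|W'-\theta''|\Big)\underset{\delta\to0}{\longrightarrow}0 .
\end{equation}
\end{theo}

\subsection{Strategy of the proofs}

\smallskip\noindent\emph{Step 1: the interaction.} The sum of the two waves solves \eqref{NLS} up to a term $S$ of size $\delta^2$. Following \cite{PV}, we do not try to make $S$ smaller. We only compute its projections on the directions of the symmetries, which requires no formula for $Q$. They give the right-hand side of \eqref{ODE}.

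\smallskip\noindent\emph{Step 2: a modified energy.} The force has size $\delta^2$ and the modulation errors have size $\|\eps\|_{H^1}^2$, so we need $\|\eps\|_{H^1}\ll\delta$. Over a time $\delta^{-1}$, the localized energy of \cite{MMT} only gives a bound of order $\delta$. We add the term $-\langle S,\eps\rangle$ to it. This is the key device of \cite{PV}, where a similar idea is credited to Martel and Nguyen \cite{MN}. It works here because $S$ rotates with almost the same frequency as the waves. A bootstrap then proves Theorem \ref{theo:limit}.

\smallskip\noindent\emph{Step 3: the limiting system.} We use the scaling of \eqref{ODE} to turn the singularity $Z=-\infty$ into a hyperbolic equilibrium, as McGehee \cite{McG} did for triple collisions. Two monotonicity formulas force every incoming orbit to have an exchange or to reach this equilibrium. They also determine the first turn of the unstable manifold. The phases between two suitable singular orbits are then stretched over all possible outcomes, and this can be iterated. The coding by numbers of turns is inspired by Moser's treatment of the Sitnikov problem \cite{Mos}. We need neither transversality nor a small parameter.

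\smallskip
Sections \ref{sec:ansatz} to \ref{sec:boot} carry out the first two steps, and Section \ref{sec:ODE} the third. Theorem \ref{maintheo} is proved in Section \ref{sec:proof}.

\subsection*{Notations}
We write $\langle u,v\rangle=\operatorname{Re}\int u\bar v$, $u\cdot v=\operatorname{Re}(u\bar v)$, $\|\cdot\|=\|\cdot\|_{H^1}$, $\partial_1=\partial_{x_1}$, $s_+=\max(s,0)$ and $\langle s\rangle=1+|s|$. The derivatives with respect to the four components of $\sigma$ are $D=(D_1,\dots,D_4)$. The letter $\eta$ denotes a positive function of $\delta$ that tends to $0$ with $\delta$ and may change from line to line.

\section{The approximate solution}\label{sec:ansatz}

\subsection{The linearized operator around one wave}

Set $A_\sigma=\omega+\beta^2+2i\beta\partial_1$. Then $-\Delta R_\sigma+A_\sigma R_\sigma=f(R_\sigma)$. Differentiating in $\sigma$ gives
\begin{equation}\label{eq:kernel}
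\mathcal L_\sigma D_kR_\sigma\in\operatorname{span}\{R_\sigma,i\partial_1R_\sigma\},\qquad\text{where }\mathcal L_\sigma=-\Delta+A_\sigma-f'(R_\sigma).
\end{equation}
If $\sigma$ depends on time, let $\vec m=(\dot y-2\beta,\ \dot\beta,\ \dot\gamma-\omega-\beta^2,\ \dot\omega)$. Since $\partial_yR_\sigma=-\partial_1R_\sigma$ and $\partial_\gamma R_\sigma=iR_\sigma$,
\begin{equation}\label{eq:dtR}
\partial_tR_\sigma=iA_\sigma R_\sigma+\vec m\cdot DR_\sigma,\qquad\partial_tD_kR_\sigma=iA_\sigma D_kR_\sigma+\vec m\cdot DD_kR_\sigma .
\end{equation}
The mass and the momentum of $R_\sigma$ are $M(\omega)$ and $\beta M(\omega)$. Differentiating them, we find
\begin{equation}\label{eq:sympl}
\langle i\vec m\cdot DR_\sigma,iR_\sigma\rangle=\tfrac12M'(\omega)\dot\omega,\qquad\langle i\vec m\cdot DR_\sigma,\partial_1R_\sigma\rangle=\tfrac12\tfrac d{dt}\big(\beta M(\omega)\big).
\end{equation}
As $M(1)M'(1)\ne0$, it follows that the antisymmetric matrix $\langle iD_lR_\sigma,D_kR_\sigma\rangle$ is invertible for $(\beta,\omega)$ near $(0,1)$.

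\subsection{The interaction term}

For two waves, the index $j$ refers to $\sigma_j$, and $R=R_1+R_2$. Fix $K\ge1$ and assume that
\begin{equation}\label{hyp:param}
|\omega_j-1|+|\beta_j|\le K\delta,\qquad \tilde Z=z-z_\delta\ge-K.
\end{equation}
In Sections \ref{sec:ansatz} and \ref{sec:mod}, the constants may depend on $K$, and $\delta$ is small depending on $K$. Set
\[
S=f(R)-f(R_1)-f(R_2),\qquad\rho=e^{-\frac9{10}z},\qquad w_j=e^{-0.99|x-y_je_1|}.
\]
By \eqref{def:zdelta}, we have
\begin{equation}\label{est:rho}
\rho\lesssim\delta^{7/4}e^{-\frac9{10}\tilde Z},\qquad\rho\le\delta,\qquad\|w_1w_2\|_{L^1\cap L^2}\lesssim\rho/z .
\end{equation}

\begin{lemm}\label{lemm:S}
We have $|f'(R)-f'(R_j)|w_j\lesssim w_1w_2$ and $\|S\|\lesssim\rho/z$. Moreover,
\begin{align*}
\langle S,iR_j\rangle&=(-1)^j\tfrac18M(1)\delta^2e^{-\tilde Z}\sin\varphi+O(\eta\delta^2e^{-\tilde Z/2}),\\
\langle S,\partial_1R_j\rangle&=-(-1)^j\tfrac18M(1)\delta^2e^{-\tilde Z}\cos\varphi+O(\eta\delta^2e^{-\tilde Z/2}).
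\end{align*}
\end{lemm}

\begin{proof}
The first bounds follow from \eqref{hyp:f}, from $|S|\lesssim|R_1||R_2|$ and from $\nabla S=\sum_j(f'(R)-f'(R_j))\nabla R_j$.

For the projections we take $j=1$; the other case is symmetric. Taylor's formula gives $|S-f'(R_1)R_2|\lesssim w_2\min(w_1,w_2)$. So replacing $S$ by $f'(R_1)R_2$ costs $\int(w_1w_2)^{3/2}\lesssim e^{-\frac75z}$. The map $f'(R_1)$ is symmetric, and it sends $iR_1$ to $if(R_1)$ and $\partial_1R_1$ to $\partial_1f(R_1)$.

Next, replacing each $(\beta_j,\omega_j)$ by $(0,1)$ costs $O(\delta\rho)$ by the mean value theorem. These two errors are $O(\eta\delta^2e^{-\tilde Z/2})$. The two projections have now become
\[
-\sin\varphi\int f(Q)\,Q(\cdot+ze_1)\qquad\text{and}\qquad\cos\varphi\int\partial_1\big(f(Q)\big)\,Q(\cdot+ze_1).
\]
As $z\to\infty$, the ratio $Q(x+ze_1)/Q(z)$ tends to $e^{-x_1}$ and is $O((1+|x|)e^{|x|})$. Also $|f(Q)|+|\nabla(f(Q))|\lesssim e^{-1.9|x|}$. By dominated convergence, both integrals equal $(c_Q+o(1))Q(z)$. Finally, Proposition \ref{propo:Q}(i) gives $Q(z)/Q(z_\delta)=e^{-\tilde Z}+O(\eta e^{-\tilde Z/2})$ for $\tilde Z\ge-K$. We conclude with \eqref{def:zdelta}.
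\end{proof}

\section{Solutions close to the approximate solution}\label{sec:mod}

\subsection{Modulation}

Let $u$ be an axial solution which is close in $H^1$ to a sum of two distant waves with $(\beta_j,\omega_j)$ near $(0,1)$. By the invertibility noted after \eqref{eq:sympl} and the implicit function theorem, there are unique nearby parameters such that $\eps=u-R$ satisfies
\begin{equation}\label{ortho}
\langle i\eps,D_kR_j\rangle=0,\qquad j=1,2,\quad k=1,\dots,4.
\end{equation}
They are $C^1$ in time. Both $\|\eps\|$ and the change in the parameters are bounded by a multiple of the initial distance. This is standard; see \cite{MMT}.

In this section we work on a time interval where \eqref{hyp:param} holds and
\begin{equation}\label{hyp:eps}
\|\eps\|^2\le\delta/z .
\end{equation}
By \eqref{eq:dtR}, the equation for $\eps$ is
\begin{equation}\label{eq:eps}
\partial_t\eps=-iB-\Xi,\qquad B=-\Delta\eps-\mathcal N-S,\qquad\Xi=\sum_j\vec m_j\cdot DR_j,
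\end{equation}
where $\mathcal N=f(R+\eps)-f(R)$. We also set $\mathcal N_2=\mathcal N-f'(R)\eps$, so that $|\mathcal N_2|\lesssim|\eps|^2+|\eps|^p$.

The conditions \eqref{ortho} include $\eps\perp R_j$ and $\eps\perp i\partial_1R_j$. Hence \eqref{eq:kernel}, Lemma \ref{lemm:S} and the Sobolev embedding give
\begin{equation}\label{est:proj}
\langle\mathcal L_j\eps,D_kR_j\rangle=0,\qquad|\langle\mathcal N-f'(R_j)\eps,D_kR_j\rangle|\lesssim\rho^2+\|\eps\|^2 .
\end{equation}

\subsection{Equations for the parameters}

\begin{propo}\label{propo:param}
Let $r=\eta e^{-\tilde Z/2}+\delta^{-2}\|\eps\|^2$. Then $|\vec m_j|\lesssim\rho/z+\|\eps\|^2\lesssim\min(\delta/z,\delta r)$, and
\begin{equation}\label{eq:param}
\dot\omega_j=-(-1)^j\frac\mu2\delta^2e^{-\tilde Z}\sin\varphi+O(\delta^2r),\qquad\dot\beta_j=\frac{(-1)^j}4\delta^2e^{-\tilde Z}\cos\varphi+O(\delta^2r).
\end{equation}
\end{propo}

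\begin{proof}
Differentiate \eqref{ortho} using \eqref{eq:eps} and \eqref{eq:dtR}. This gives
\[
\langle i\Xi,D_kR_j\rangle=-\langle S,D_kR_j\rangle+\langle\mathcal L_j\eps,D_kR_j\rangle-\langle\mathcal N-f'(R_j)\eps,D_kR_j\rangle+O(|\vec m_j|\|\eps\|).
\]
On the left, the other wave contributes $O(\rho|\vec m_{3-j}|)$. The bound on $\vec m_j$ follows from \eqref{est:proj} and the invertibility of the matrix. Inserting this bound, we get
\[
\langle i\vec m_j\cdot DR_j,D_kR_j\rangle=-\langle S,D_kR_j\rangle+O(\rho^2+\|\eps\|^2).
\]
Now \eqref{eq:param} follows from \eqref{eq:sympl}, Lemma \ref{lemm:S} and $|\omega_j-1|+|\beta_j|\lesssim\delta$.
\end{proof}

\subsection{The modified energy}

Let $\chi$ be smooth, equal to $0$ on $(-\infty,-\frac14]$ and to $1$ on $[\frac14,\infty)$. Define
\[
\chi_1=\chi\Big(\frac{x_1-\frac12(y_1+y_2)}z\Big),\quad\chi_2=1-\chi_1,\quad a=\sum_j(\omega_j+\beta_j^2)\chi_j,\quad b=\sum_j\beta_j\chi_j .
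\]
The operator $A=a+2ib\partial_1+i(\partial_1b)$ is symmetric, and it equals $A_j$ within distance $z/4$ of the $j$-th centre. We have $|a-1|+|b|\lesssim\delta$. By Proposition \ref{propo:param}, for $1\le l\le3$,
\begin{equation}\label{est:A}
|\partial_1^la|+|\partial_1^lb|+|\partial_ta|+|\partial_tb|+\|(A-A_j)R_j\|_{L^\infty}+\|(A-A_j)D_kR_j\|_{L^2}\lesssim\delta/z .
\end{equation}
With $\Psi=F(R+\eps)-F(R)-f(R)\cdot\eps$, we set
\[
\mathcal F=\frac12\int|\nabla\eps|^2+\frac12\langle A\eps,\eps\rangle-\int\Psi-\langle S,\eps\rangle .
\]

\begin{propo}\label{propo:energy}
We have $|\mathcal F|\lesssim\|\eps\|^2+\rho^2$, $\|\eps\|^2\le C\mathcal F+C\rho^2$, and
\begin{equation}\label{est:dF}
\Big|\frac{d\mathcal F}{dt}\Big|\lesssim\frac\delta z\|\eps\|^2+\rho^2 .
\end{equation}
\end{propo}

\begin{proof}
Up to $O(\eta\|\eps\|^2+\rho\|\eps\|)$, the functional equals $\frac12\langle(-\Delta+1-f'(R))\eps,\eps\rangle$. This gives the first bound. Next, split $\eps$ with a quadratic partition of unity at scale $z$. Near the $j$-th wave, $R$ is close to $e^{i\gamma_j}Q(\cdot-y_je_1)$. By \eqref{ortho}, the corresponding piece satisfies the conditions of Proposition \ref{propo:Q}(iii) up to $O(\eta\|\eps\|)$, after a translation and a change of phase. This proves the second bound.

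It is enough to prove \eqref{est:dF} for $H^2$ solutions, since its integrated form passes to the limit in $H^1$. The gradients of $\Psi$ with respect to $\eps$ and $R$ are $\mathcal N$ and $\mathcal N_2$. Therefore
\[
\frac{d\mathcal F}{dt}=\langle B+A\eps,\partial_t\eps\rangle+\frac12\langle(\partial_tA)\eps,\eps\rangle-\langle\mathcal N_2,\partial_tR\rangle-\langle\partial_tS,\eps\rangle .
\]
Using \eqref{eq:eps} and $\langle B,iB\rangle=0$, we write this as $I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=\langle iA\eps,-\Delta\eps\rangle+\tfrac12\langle(\partial_tA)\eps,\eps\rangle, &I_2&=-\langle iA\eps,\mathcal N\rangle-\langle\mathcal N_2,\partial_tR\rangle,\\
I_3&=\langle iAS-\partial_tS,\eps\rangle,&I_4&=-\langle B+A\eps,\Xi\rangle .
\end{align*}

\emph{Estimate for $I_1$.} Integration by parts gives
\[
\langle iA\eps,-\Delta\eps\rangle=\int(\partial_1a)\,(i\eps)\cdot\partial_1\eps-2\int(\partial_1b)|\partial_1\eps|^2+\frac12\int(\partial_1^3b)|\eps|^2 .
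\]
So $|I_1|\lesssim\frac\delta z\|\eps\|^2$ by \eqref{est:A}.

\emph{Estimate for $I_2$.} By \eqref{eq:dtR} and \eqref{est:A}, $\|\partial_tR-iAR\|_{L^\infty}\lesssim\delta/z$. Gauge invariance gives $\mathcal N\cdot i\eps+\mathcal N_2\cdot iR=0$, and the chain rule gives $\mathcal N\cdot\partial_1\eps+\mathcal N_2\cdot\partial_1R=\partial_1\Psi$. Hence
\[
\langle iA\eps,\mathcal N\rangle+\langle iAR,\mathcal N_2\rangle=\int(\partial_1b)\,(2\Psi-\mathcal N\cdot\eps-\mathcal N_2\cdot R),
\]
and $|I_2|\lesssim\frac\delta z\|\eps\|^2$.

\emph{Estimate for $I_3$.} This is where the correction $-\langle S,\eps\rangle$ acts. By gauge invariance,
\[
\partial_tS-iS=\sum_j\big(f'(R)-f'(R_j)\big)(\partial_tR_j-iR_j),
\]
and $|\partial_tR_j-iR_j|\lesssim\delta w_j$. Also $\|(A-1)S\|_{L^2}\lesssim\delta\|S\|$. By Lemma \ref{lemm:S}, $|I_3|\lesssim\frac\delta z\rho\|\eps\|$.

\emph{Estimate for $I_4$.} For each $j$,
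\[
B+A\eps=\mathcal L_j\eps+(A-A_j)\eps-(\mathcal N-f'(R_j)\eps)-S .
\]
By \eqref{est:proj}, \eqref{est:A} and Proposition \ref{propo:param},
\[
|I_4|\lesssim(\rho+\|\eps\|^2)\Big(\frac\delta z\|\eps\|+\rho+\|\eps\|^2\Big).
\]
Together with \eqref{hyp:eps}, these four bounds give \eqref{est:dF}.
\end{proof}

\section{Validity of the limiting system}\label{sec:boot}

\subsection{Incoming and escaping orbits}

The system \eqref{ODE} conserves
\[
H=\frac12(Z')^2-\frac1{2\mu}(\theta')^2-e^{-Z}\cos\theta .
\]
A contraction argument on $(-\infty,-s_0]$, with $s_0$ large, shows that \eqref{ODE:in} defines a unique solution. The convergence in \eqref{ODE:in} is exponential, the solution depends continuously on $\vartheta$, and $H=\frac12(V^2-\Omega^2/\mu)$.

\begin{lemm}[Escape]\label{lemm:escape}
Assume that $Z'>0$ and $E_0=(Z')^2-2e^{-Z}>0$ at some time $s_0$. Then the solution exists for all $s\ge s_0$, it satisfies $(Z')^2-2e^{-Z}\ge E_0$ and $Z'\ge\sqrt{E_0}$ there, and $Z'$ and $\theta'$ have limits. If $H\le0$, then also $(\theta')^2\ge\mu E_0$ for $s\ge s_0$.
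\end{lemm}

\begin{proof}
The derivative of $(Z')^2-2e^{-Z}$ is $2Z'e^{-Z}(1-\cos\theta)$, which is nonnegative as long as $Z'>0$. So $Z'\ge\sqrt{E_0}$, and the right-hand side of \eqref{ODE} decays exponentially. The last claim follows from the formula for $H$.
\end{proof}

Every regular orbit eventually satisfies the hypothesis of this lemma, which is an open condition. Hence the regular phases form an open set, on which $V^+$ is continuous. On a compact set $J$ of regular phases, there are $c,C_1>0$ such that
\begin{equation}\label{est:Z}
c|s|-C_1\le Z(s)\le C_1\langle s\rangle,\qquad|Z'(s)|+|\theta'(s)|\le C_1\qquad(s\in\R).
\end{equation}

\subsection{Proof of Theorem \ref{theo:limit}}

Let $K=C_1+2$. We assume on $(-\infty,s^\star)$, where $s^\star\le\delta^{-\alpha}$, that the decomposition exists and satisfies \eqref{hyp:param}, \eqref{hyp:eps} and
\begin{equation}\label{boot}
d(s):=|\tilde Z-Z|+|\tilde\theta-\theta|\le1+\frac c2s_+ .
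\end{equation}
By \eqref{incoming}, $\eps$ and $\sigma_j-\sigma_j^0$ decay faster than any power of $|t|$ at $-\infty$. So these assumptions hold near $-\infty$. We now improve them strictly. By \eqref{est:Z} and \eqref{boot},
\[
\tilde Z\ge\frac c2|s|-C_1-1,\qquad\langle s\rangle\lesssim z\lesssim z_\delta+\langle s\rangle .
\]

\smallskip\noindent\emph{Closing the bound on $\eps$.} By Proposition \ref{propo:energy},
\[
\frac{d\mathcal F}{ds}\le\frac Cz\mathcal F+\frac C\delta\rho^2,\qquad\rho^2\lesssim\delta^{7/2}e^{-c|s|/2}.
\]
For $s'\le s$, the factor $\exp(\int_{s'}^sC/z)$ is at most $\langle s'\rangle^N\langle s_+\rangle^N$, where $N$ depends only on $K$ and $J$. Since $\mathcal F$ decays faster than any power at $-\infty$, we can integrate from there. We obtain
\begin{equation}\label{est:eps}
\|\eps\|^2\lesssim\delta^{5/2}e^{cs/4}\quad(s\le0),\qquad\|\eps\|^2\lesssim\delta^{5/2}\langle s\rangle^N\quad(s\ge0).
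\end{equation}
Choose $\alpha=\frac1{5(N+2)}$. For small $\delta$, this gives $\|\eps\|\le\delta^{9/8}$ and $\|\eps\|^2\le\frac\delta{2z}$. It also gives
\begin{equation}\label{est:r}
\sup_{s<s^\star}r+\int_{-\infty}^{s^\star}\langle s\rangle r\,ds\le\eta .
\end{equation}

\smallskip\noindent\emph{Closing the bounds on the parameters.} Proposition \ref{propo:param} yields
\begin{align*}
\tilde Z'&=U+O(r),&U'&=-e^{-\tilde Z}\cos\tilde\theta+O(r),\\
\tilde\theta'&=W+O(r),&W'&=\mu e^{-\tilde Z}\sin\tilde\theta+O(r).
\end{align*}
Subtracting \eqref{ODE}, we find
\begin{equation}\label{est:diff}
|U'-Z''|+|W'-\theta''|\lesssim e^{-c|s|/2}d+r .
\end{equation}
Integrate twice from $-\infty$, and use $s-s'\le\langle s_+\rangle\langle s'\rangle$ for $s'\le s$. By \eqref{est:r}, the bounded function $\tilde d=d/\langle s_+\rangle$ satisfies
\[
\tilde d(s)\lesssim\eta+\int_{-\infty}^s\langle s'\rangle^2e^{-c|s'|/2}\,\tilde d(s')\,ds' .
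\]
Gronwall's lemma gives $\tilde d\le\eta$, which improves \eqref{boot}. Then \eqref{est:diff} gives \eqref{est:limit} on $(-\infty,s^\star)$.

The leading terms in \eqref{eq:param} cancel when we sum over $j$. Hence $|\omega_1+\omega_2-2|+|\beta_1+\beta_2|\le\eta\delta$. With the bounds on $U$ and $W$, this gives $|\omega_j-1|+|\beta_j|\le(C_1+1)\delta$.

All the assumptions are strictly improved and $u$ stays bounded in $H^1$. By continuity, they hold up to $s=\delta^{-\alpha}$. The bound on $\dot\beta_j$ follows from \eqref{eq:param}. \qed

\section{Symbolic dynamics for the limiting system}\label{sec:ODE}

\subsection{Scale-invariant coordinates}

Set $X=e^{Z/2}Z'$, $Y=e^{Z/2}\theta'$ and $d\tau=e^{-Z/2}ds$. In this section a dot denotes $d/d\tau$. The system \eqref{ODE} becomes
\begin{equation}\label{McG}
\dot X=\tfrac12X^2-\cos\theta,\qquad\dot Y=\tfrac12XY+\mu\sin\theta,\qquad\dot\theta=Y .
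\end{equation}
The function $h=He^Z=\frac12X^2-\frac1{2\mu}Y^2-\cos\theta$ satisfies $\dot h=Xh$. We work in the invariant region $h\le0$. The hypothesis of Lemma \ref{lemm:escape} reads $X>\sqrt2$.

The system \eqref{McG} is invariant under $\theta\mapsto\theta+2\pi$, under $(Y,\theta)\mapsto(-Y,-\theta)$, and under the reversal $(\tau,X,Y)\mapsto(-\tau,-X,-Y)$. Its equilibria are
\[
\bc_k=(-\sqrt2,0,2\pi k),\qquad\be_k=(\sqrt2,0,2\pi k),\qquad k\in\mathbb Z .
\]
The eigenvalues at $\bc_k$ are $-\sqrt2$ and the roots of $\lambda^2+\lambda/\sqrt2=\mu$. From now on, $\lambda$ is the positive root. Thus $\bc_k$ is hyperbolic with a one-dimensional unstable manifold, and by reversal $\be_k$ has a one-dimensional stable manifold.

The lines $\{Y=\sin\theta=0\}$ are invariant. On every other orbit the zeros of $Y$ are simple, and we call them \emph{turning points}. At such a point, $X^2\le2\cos\theta$. Using the first two symmetries, we identify it with a point of
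\[
\Sigma=\{(\theta,X):\ 0<\theta\le\tfrac\pi2,\ X^2\le2\cos\theta\}.
\]
We write $q_0=(0,-\sqrt2)$ for the corner of $\overline\Sigma$ that represents $\bc_0$.

A \emph{leg} is a maximal piece of orbit on which $Y>0$. On a leg we may use $\theta$ as the variable, and we denote by $\Theta\le\infty$ its supremum. Each point of $\Sigma$ starts a leg. For $\Omega>0$, the orbit \eqref{ODE:in} begins with a leg.

\begin{lemm}\label{lemm:legs}
A leg with $\Theta<\infty$ satisfies one of the following, for some integer $k$.
\begin{itemize}
\item[(a)] It ends at a turning point and $2\pi k-\frac\pi2\le\Theta<2\pi k$. We then say that it has \emph{type $k$}.
\item[(b)] It converges to $\bc_k$. We then say that it \emph{falls into} $\bc_k$.
\item[(c)] It converges to $\be_k$, and $h=0$.
\end{itemize}
\end{lemm}

\begin{proof}
Since $h\le0$, we have $|X|\lesssim1+Y$, so $\frac d{d\theta}Y^2\lesssim1+Y^2$. Hence the leg is bounded forward in time. If it ends at a finite time, then $\sin\Theta<0$ and $\cos\Theta\ge0$, which is (a).

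Otherwise $Y$ is integrable and $\dot Y$ is bounded, so $Y\to0$. Then $\dot Y\to\mu\sin\Theta$, so $\sin\Theta=0$, and $h\le0$ gives $\Theta\in2\pi\mathbb Z$. Now $X$ is bounded and $\dot X=\frac12X^2-1+o(1)$, so $X\to\pm\sqrt2$. If the limit is $\sqrt2$, the equation $\dot h=Xh$ forces $h=0$.
\end{proof}

Having type $k$ is an open condition. The \emph{endpoint} of such a leg is the point of $\Sigma$ that represents its final turning point. It depends continuously on the leg.

\subsection{Two monotonicity formulas}

Define
\[
\psi=XY+\sin\theta,\qquad\Phi=\tfrac12Y^2+(\mu-\tfrac12)\cos\theta .
\]
From \eqref{McG} we get $\dot\psi=X(\psi+(\mu-1)\sin\theta)$. On a leg, $X=(\psi-\sin\theta)/Y$, and therefore
\begin{equation}\label{eq:mono}
\frac{d\psi}{d\theta}=\frac{\psi\big(\psi+(\mu-2)\sin\theta\big)-(\mu-1)\sin^2\theta}{Y^2},\qquad\frac{d\Phi}{d\theta}=\frac\psi2 .
\end{equation}

\begin{lemm}\label{lemm:mono}
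If $\mu\le1$, no leg joins two turning points. If $\mu>1$, the following holds.
\begin{itemize}
\item[(i)] On a leg, the conditions $\psi\le0$ and $\psi<0$ are preserved as $\theta$ increases.
\item[(ii)] If $0<\sqrt\mu\,V<\Omega$, the first leg of the orbit \eqref{ODE:in} has $\Theta<\infty$.
\item[(iii)] Given $H<0$ and $L$, the legs with energy $H$ that start in $\Sigma$, end at a turning point and satisfy $Z\le L$ have bounded type.
\end{itemize}
\end{lemm}

\begin{proof}
By \eqref{eq:mono} and Gronwall's lemma, $\psi>0$ is preserved if $\mu\le1$, and (i) holds if $\mu>1$. On a leg that joins two turning points, $\psi=\sin\theta$ is positive at the start and negative at the end. This proves the first claim.

Let $\mu>1$. Suppose that a leg covers an interval $I=[\frac\pi4,\frac{3\pi}4]+2\pi k$, with $Y\le Y_0$ there. By \eqref{eq:mono}, there are $\psi_0,c_0>0$, depending only on $\mu$ and $Y_0$, such that $d\psi/d\theta\le-c_0$ at every point of $I$ where $|\psi|\le\psi_0$. So for $\varsigma\le\psi_0$, the set $\{|\psi|\le\varsigma\}\cap I$ is an interval of length at most $2\varsigma/c_0$. It follows that
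\begin{equation}\label{est:psi}
\int_I|\psi|\,d\theta\ge c(Y_0)>0 .
\end{equation}

In (ii), $\psi=e^ZZ'\theta'+\sin\theta$ is negative near $s=-\infty$, hence on the whole leg. So $\Phi$ decreases. Going forward, $Y$ is then bounded and $\int|\psi|\,d\theta$ is finite. By \eqref{est:psi}, $\Theta<\infty$.

In (iii), $\psi$ changes sign once, and $\Phi$ is maximal at a point where $\psi=0$. There $|XY|\le1$, so $Y\le1$ or $|X|\le1$. The formula for $h$ gives $Y^2\le3\mu+2\mu|H|e^L$ at this point. Hence $\Phi$, $Y$ and $\int|\psi|\,d\theta$ are bounded on the leg in terms of $\mu$, $H$ and $L$. We conclude by \eqref{est:psi}.
\end{proof}

\subsection{The separatrix}\label{sec:sep}

From now on, $\mu>1$, which is equivalent to $\lambda>1/\sqrt2$. Let $\Gamma$ be the branch of the unstable manifold of $\bc_0$ that leaves along $Y\sim\lambda\theta>0$. It lies in $\{h=0\}$, because $\dot h=Xh$. On this surface,
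\begin{equation}\label{eq:zero}
\dot X=\frac{Y^2}{2\mu},\qquad\text{and on a leg,}\qquad\frac{dX}{d\theta}=\frac{\sqrt{X^2-2\cos\theta}}{2\sqrt\mu}.
\end{equation}
In particular, $X$ increases strictly along $\Gamma$. As long as $X<\sqrt2$, we have $0<\theta<2\pi$, since $X^2\ge2\cos\theta$. There are two cases.
\begin{itemize}
\item $X<\sqrt2$ for all time. Then $\Gamma$ is bounded and $Y=0$ on its limit set. So it converges to $\be_0$ or $\be_1$. We define $\mathcal E$ as the set of $\mu>1$ for which this happens.
\item $X$ eventually exceeds $\sqrt2$. By Lemma \ref{lemm:escape}, $\Gamma$ has finitely many turning points $q_1,\dots,q_\nu\in\Sigma$. This defines $\nu(\mu)$. The leg from $q_j$ has type $1$ if $1\le j<\nu$, and $X\to+\infty$ on the leg from $q_\nu$.
\end{itemize}

\begin{lemm}\label{lemm:sep}
The first leg of $\Gamma$ has type $1$, so that $\nu\ge1$. If $1<\mu<3$, then $\mu\notin\mathcal E$ and $\nu=1$. The set $\mathcal E$ is discrete and contains $3$.
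\end{lemm}

\begin{proof}
\emph{The first leg.} Near $\bc_0$, $\psi\sim(1-\sqrt2\lambda)\theta<0$. So $\psi<0$ on the whole first leg, and $\Phi$ decreases strictly from its initial value $\mu-\frac12$. Since $(\mu-\frac12)\cos\theta\le\Phi$, we get $\Theta<2\pi$. By Lemma \ref{lemm:legs}, the leg has type $1$. Write it as $X=X_\mu(\theta)$. The inequality $\psi<0$ also gives $X_\mu<0$ on $(0,\pi]$.

\smallskip\noindent\emph{The case $1<\mu<3$.} The identity $\cos\theta=4\cos^3\frac\theta3-3\cos\frac\theta3$ shows that
\[
X_3(\theta)=-\sqrt2\cos^{3/2}(\theta/3),\qquad0<\theta\le\tfrac{3\pi}2,
\]
solves \eqref{eq:zero} for $\mu=3$. It is the first leg of $\Gamma$ for this value.

As $\theta\to0$, we have $X_\mu+\sqrt2\sim\theta^2/(4\lambda+2\sqrt2)$, and $\lambda$ increases with $\mu$. So $X_\mu>X_3$ near $0$. The two graphs cannot meet in $(0,\frac{3\pi}2)$, because at a meeting point $X_\mu$ would have the larger slope. Suppose that $X_\mu(\frac{3\pi}2)=0$. Just before $\frac{3\pi}2$, the two slopes would be equivalent to $\sqrt{-2\cos\theta}/(2\sqrt\mu)$ and $\sqrt{-2\cos\theta}/(2\sqrt3)$. This would give $X_\mu<X_3$ there, a contradiction. Hence $q_1=(\theta_1,\xi)$ with $\xi>0$.

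By the symmetries, $\hat X(\theta)=-X_\mu(2\pi-\theta)$ is a leg that starts at $(\theta_1,-\xi)$ and converges to $\be_1$. It is the only leg converging to $\be_1$, since the stable manifold is one-dimensional. The leg from $q_1$ starts above $\hat X$ and cannot cross it.

On $[\frac{3\pi}2,2\pi)$, we have $\hat X>0$ and $\hat X^2>2\cos\theta$. So the leg from $q_1$ cannot turn in this interval, and it cannot converge to $\be_1$ or $\bc_1$. It therefore crosses $\theta=2\pi$, where $X>\sqrt2$. Thus $\mu\notin\mathcal E$ and $\nu=1$.

\smallskip\noindent\emph{The set $\mathcal E$.} The stable branches of $\be_0$ and $\be_1$ that enter them from $0<\theta<2\pi$ are the images of $\Gamma$ under the reversals $(X,Y,\theta)\mapsto(-X,-Y,\theta)$ and $(X,Y,\theta)\mapsto(-X,Y,2\pi-\theta)$. So $\mu\in\mathcal E$ if and only if $\Gamma$ contains a fixed point of one of these maps. This means that $Y(\theta-\pi)=0$ at the unique point of $\Gamma$ where $X=0$. The formula for $X_3$ shows that $3\in\mathcal E$.

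The zeros of $Y(\theta-\pi)$ along $\Gamma$ are simple. Let $\xi_n(\mu)$ be the value of $X$ at the $n$-th zero. This function is analytic wherever it is defined, and $\mu\in\mathcal E$ if and only if some $\xi_n(\mu)$ vanishes.

Fix $\mu_*>1$, and a point of its separatrix where $X>0$ and $Y(\theta-\pi)\ne0$. Let $n_*$ be the number of zeros before this point. For $\mu$ near $\mu_*$, the functions $\xi_1,\dots,\xi_{n_*}$ are defined, and the others cannot vanish. So if $\mathcal E$ accumulates at $\mu_*$, some $\xi_n$ vanishes on an open interval. The same observation shows that a maximal such interval has no endpoint in $(1,\infty)$. This contradicts $\mathcal E\cap(1,3)=\emptyset$.
\end{proof}

\subsection{Passing near the singularity}

By a \emph{family of legs}, we mean the legs through a point that depends continuously on a real parameter, has $h<0$, and either lies in $\Sigma$ or has $Y>0$.

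\begin{lemm}\label{lemm:near}
\begin{itemize}
\item[(i)] The leg from a point of $\Sigma$ close to $q_0$ has type $1$. Its endpoint tends to $q_1$ as the point tends to $q_0$.
\item[(ii)] Suppose that one leg of a family falls into $\bc_k$. Then each nearby leg falls into $\bc_k$, or has type $k$, or has type $k+1$. As we approach the falling leg, the endpoints of the legs of type $k$ tend to $q_0$, and those of the legs of type $k+1$ tend to $q_1$.
\end{itemize}
\end{lemm}

\begin{proof}
Fix a small ball around $\bc_0$. Inside it, the quadrant $\{\theta>0,\ Y>0\}$ is forward invariant. An orbit that enters this quadrant very close to $\bc_0$ has $\theta$ increasing, so it leaves the ball. Since $\bc_0$ is hyperbolic, it leaves close to the unstable manifold, hence close to $\Gamma$. It then follows the first leg of $\Gamma$, and turns near $q_1$. This proves (i).

For (ii), we may take $k=0$. The nearby legs come as close to $\bc_0$ as we like, inside the quadrant $\{\theta<0<Y\}$. There $|\theta|$ and $Y$ decrease, and by the equation for $X$, the orbit stays close to $\bc_0$. If it never leaves this quadrant, it falls into $\bc_0$. If it leaves through $Y=0$, it has type $0$ and its endpoint is close to $q_0$. If it leaves through $\theta=0$, the first part of the proof applies.
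\end{proof}

\begin{lemm}\label{lemm:split}
Consider a family of legs on a compact interval. Assume that $\Theta<2\pi(k-1)$ at one end and $\Theta>2\pi k$ at the other. Then there is an open subinterval on which all the legs have type $k$. Their endpoints tend to $q_0$ at one end of this subinterval and to $q_1$ at the other.
\end{lemm}

\begin{proof}
For each integer $j$, the set $\{\Theta>2\pi j\}$ is open by continuous dependence. The set $\{\Theta<2\pi j\}$ is open by Lemmata \ref{lemm:legs} and \ref{lemm:near}(ii). Hence $\{\Theta\le2\pi(k-1)\}$ and $\{\Theta\ge2\pi k\}$ are closed, disjoint and nonempty.

Choose an open interval disjoint from both sets, with one end in each. Its legs have type $k$. By the same openness, $\Theta=2\pi(k-1)$ at one end and $\Theta=2\pi k$ at the other. Since $h<0$, these two legs fall into $\bc_{k-1}$ and $\bc_k$. We conclude by Lemma \ref{lemm:near}(ii).
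\end{proof}

\subsection{Construction of the windows}

\begin{propo}\label{propo:windows}
Let $\mu\in(1,\infty)\setminus\mathcal E$ and $0<\sqrt\mu\,V<\Omega$. For each word $w=(k_1,\dots,k_n)$, there is a nonempty open interval $J_w$ of regular phases, on which $V^+$ is unbounded, with the following property. For $\vartheta\in J_w$, the orbit \eqref{ODE:in} has exactly $(n+1)\nu$ turning points, and the leg from the $j$-th one to the next has the type $l_j$ defined in Theorem \ref{maintheo}. These intervals accumulate on a Cantor set as stated there.
\end{propo}

\begin{proof}
Here $H<0$. Let $\pi_j(\vartheta)\in\Sigma$ be the $j$-th turning point of the orbit \eqref{ODE:in}. We say that a bounded open interval $I$ is an \emph{$(a,b)$-arc of order $j$} if $\pi_j$ is defined and continuous on $I$, tends to $q_a$ at one end, and tends to $q_b$ at the other.

\smallskip\noindent\emph{Step 1: there is a $(0,1)$-arc of order $1$.} By Lemma \ref{lemm:mono}(ii), $\Theta(\vartheta)$ is finite for the first leg. Moreover, $\Theta(\vartheta+2\pi)=\Theta(\vartheta)+2\pi$. So Lemma \ref{lemm:split} applies on a long enough interval.

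\smallskip\noindent\emph{Step 2: the legs of type $1$.} Let $I$ be an $(a,b)$-arc of order $j$, with $a<b<\nu$. We claim that it contains an $(a',b+1)$-arc of order $j+1$, with $a'\le b$, on which the leg from $\pi_j$ has type $1$.

Near the end $q_b$, this leg has type $1$ and $\pi_{j+1}\to q_{b+1}$. Let $I'\subset I$ be the largest interval adjacent to this end on which the type is $1$. If $I'=I$, then $\pi_{j+1}\to q_{a+1}$ at the other end. This follows from continuity if $a\ge1$, and from Lemma \ref{lemm:near}(i) if $a=0$. Otherwise, the other end of $I'$ is a point of $I$ where $\Theta\le2\pi$ and the type is not $1$. That leg falls into $\bc_1$, and $\pi_{j+1}\to q_0$ by Lemma \ref{lemm:near}(ii). This proves the claim.

After $\nu-1$ applications, a $(0,1)$-arc of order $j$ contains an $(a,\nu)$-arc of order $j+\nu-1$, with $a<\nu$.

\smallskip\noindent\emph{Step 3: escape or return.} Let $I$ be an $(a,\nu)$-arc of order $j$, with $a<\nu$. The leg from $q_\nu$ reaches $X>2$. So does the leg from $\pi_j(\vartheta)$, after a bounded time $\tau$, when $\vartheta$ is near the end $q_\nu$. By Lemma \ref{lemm:escape}, such a phase is regular, there is no further turning point, and $\Theta=\infty$.

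At the point where $X=2$, that lemma gives $(V^+)^2\ge2e^{-Z}=2H/h$. Now $H<0$ is fixed, while $h\to0$ at the end $q_\nu$, because $\Gamma\subset\{h=0\}$. Hence $V^+\to\infty$ at this end.

Near the end $q_a$, the leg has type $1$. By Lemma \ref{lemm:split}, for every $k\ge2$ there is a $(0,1)$-arc of order $j+1$, with closure in $I$, on which the leg from $\pi_j$ has type $k$.

\smallskip\noindent\emph{Step 4: iteration.} By induction on $n$, each word $w=(k_1,\dots,k_n)$ has an $(a,\nu)$-arc $I_w$ of order $(n+1)\nu$, with $a<\nu$, on which the successive legs have the types $l_j$. Moreover, $\overline{I_{(w,k)}}\subset I_w$. Let $\vartheta_w$ be the end $q_\nu$ of $I_w$. We take for $J_w\subset I_w$ a small interval adjacent to $\vartheta_w$, given by Step 3.

Let $\mathcal A$ be the set of phases whose every neighbourhood contains, for arbitrarily long words $w$, a subinterval of $J_w$ on which $V^+$ is unbounded. This set is closed. Given an infinite sequence $k_1,k_2,\dots\ge2$, let $w_n=(k_1,\dots,k_n)$, and let $\vartheta$ be a limit point of the sequence $(\vartheta_{w_n})$. Then $\vartheta\in\mathcal A$. Also $\vartheta\in I_{w_n}$ for every $n$, so the orbit of $\vartheta$ determines the sequence $(k_i)$. Thus $\mathcal A$ is uncountable. Being closed, it contains a Cantor set.
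\end{proof}

\section{Proof of Theorem \ref{maintheo}}\label{sec:proof}

We take $J_w$ and $\mathcal C$ from Proposition \ref{propo:windows}, and apply Theorem \ref{theo:limit} to the compact set $J\subset J_w$. This gives (i). Statement (iv) follows from \eqref{est:limit}, since $Z'\to V^+$ uniformly on $J$ and $z_\delta=o(\delta^{-\alpha})$.

By Theorem \ref{theo:limit}, $(\omega_1-\omega_2)/\delta=W+O(\delta)$ in the $C^1$ norm in $s$. So the difference between this function and $\theta'$ tends to $0$ in $C^1((-\infty,\delta^{-\alpha}])$. The function $\theta'$ has exactly $(n+1)\nu$ zeros $s_j$, and they are simple. It is bounded away from $0$ near $\pm\infty$, by \eqref{ODE:in} and Lemma \ref{lemm:escape}. All of this is uniform on $J$. Hence, for small $\delta$, there are exactly $(n+1)\nu$ exchanges $t_j$, and $\delta t_j\to s_j$.

Since $h<0$, a leg of type $l$ from $\Sigma$ starts in $(0,\frac\pi2)$ and ends in $(2\pi l-\frac\pi2,2\pi l)$. So the variation of $\theta$ along it lies in $((2l-1)\pi,2l\pi)$. Together with \eqref{est:limit}, this proves (ii).

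At a turning point, $e^{-Z}\cos\theta=\frac12(Z')^2-H\ge|H|$. So $Z(s_j)\le-\ln|H|$, and we can take $C_0=1-\ln|H|$. By Lemma \ref{lemm:mono}(iii), there is $k_L$ such that $Z$ exceeds $L+1$ on every leg from $\Sigma$ with energy $H$ and type at least $k_L$. Together with \eqref{est:limit}, this proves (iii). \qed

\end{document}
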